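# Cartan flows on affine buildings are exponentially mixing of all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper establishes exponential mixing of all orders for the Cartan flow of any lattice on an irreducible affine building of dimension at least two. The result covers the exotic buildings, which do not come from algebraic groups. In place of root groups, we use an identity which relates conditional expectations on half-apartments to reflections in walls, and with it we fold an arbitrary correlation down to a correlation of two functions. The resulting exponent depends only on the Coxeter type. As applications, we obtain a central limit theorem and the rigidity of Hölder cocycles.

## 1. Introduction

A lattice in a semisimple group of higher rank gives rise to a Weyl chamber flow, or Cartan flow. Over a non-archimedean local field this flow has a combinatorial description, studied by Mozes [Moz95]: a point is an apartment of the Bruhat–Tits building taken modulo the lattice, and the flow slides the apartment along itself. This description makes sense for every affine building. In dimension two, however, there are infinitely many *exotic* buildings which admit lattices but have no underlying algebraic group, and for these the usual tools of homogeneous dynamics are missing. In this paper, we use only walls and gates to prove that all of these flows are exponentially mixing of all orders.

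### 1.1. Apartments and Cartan flows

Let $(W,S)$ be an irreducible affine Coxeter system acting on a Euclidean space of dimension $r\ge2$, with translation subgroup $\Lambda\cong\mathbb Z^r$. We identify $W$ with its set of alcoves. Write $d(v,w)$ for the largest number of mutually parallel walls separating $v$ from $w$. This metric is bi-Lipschitz equivalent to the word metric. Let $B_R$ be its ball of radius $R$ about $1$.

Let $X$ be a thick, locally finite building of type $(W,S)$, and let $q+1\geq 3$ be the least number of chambers in a panel. Let $\Gamma$ be a lattice of type-preserving automorphisms of $X$, not necessarily cocompact. A *marked apartment* is a map $\varphi:W\to X$ which preserves the Weyl distance. The set $\Omega$ of $\Gamma$-orbits of marked apartments carries a natural probability measure $m$, which is preserved by the action $(\varphi\cdot w)(v)=\varphi(wv)$ of $W$. The *Cartan flow* is the action of $\Lambda$ on $(\Omega,m)$. For a function $f$ on $\Omega$ we put $(wf)(\varphi)=f(\varphi\cdot w)$.

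In the homogeneous setting, mixing of all orders goes back to Mozes [Moz92]. Björklund, Einsiedler, and Gorodnik [BEG20] made it exponential, including for $p$-adic groups. Both works use unipotent subgroups. For exotic buildings, Bader, Caprace, and Lécureux [BCL19] proved ergodicity of the singular Cartan flow in type $\tilde A_2$. Lécureux and Witzel [LW26] treated cocompact lattices in all two-dimensional types, and showed that every nontrivial translation is ergodic. As far as we know, it has remained open whether the Cartan flow of an exotic lattice is mixing of all orders, and whether correlations decay exponentially in singular directions.

Higher order mixing is not a formal consequence of mixing here. For cocompact $\Gamma$ the Cartan flow has zero entropy, and Ledrappier's example [Led78] is a $\mathbb Z^2$-action of zero entropy which is mixing but not mixing of order three. The following example shows that apartments contain long-range dependencies like those in Ledrappier's example.

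**Example 1.1.** In type $\tilde A_2$, translate the base alcove to the six corners of a large regular hexagon whose sides are parallel to walls. No wall separates one of these alcoves from the other five. Hence the chamber which $\varphi$ assigns to any one corner is determined by the chambers at the other corners, however large the hexagon is.

### 1.2. Main results

For $0<\theta\le1$ and a real function $f$ on $\Omega$, let $\|f\|_\theta$ be the least $M$ such that $|f|\le M$ and
$$|f(\varphi)-f(\varphi')|\le Mq^{-\theta(R+1)}\quad\text{whenever $\varphi$ and $\varphi'$ agree on } B_R,\ R\ge 0 .$$
We call $f$ *Hölder* if $\|f\|_\theta<\infty$ for some $\theta$. Our main theorem is as follows.

**Theorem 1.2.** *There are constants $\kappa>0$ and $D_0$, depending only on $(W,S)$, with the following property. Let $X$ and $\Gamma$ be as above, let $k\ge2$, and let $w_1,\dots,w_k\in W$ satisfy $D:=\min_{i\ne j}d(w_i,w_j)\ge D_0$. Then for all $0<\theta\le 1$ and all $f_1,\dots,f_k$ with $\|f_i\|_\theta\le1$,*
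$$\left|\int_\Omega\prod_{i=1}^k w_if_i\,dm-\prod_{i=1}^k\int_\Omega f_i\,dm\right|\le\left(\frac{3}{1-2^{-\theta/2}}\right)^{k}q^{-\kappa\theta D}.$$
*In particular, the Cartan flow is mixing of all orders.*

For functions of a single chamber, the dependence on $k$ is at most linear. We regard a function $f$ on $\Gamma\backslash X$ as the function $\varphi\mapsto f(\varphi(1))$ on $\Omega$.

**Theorem 1.3.** *Let $\kappa$, $D_0$ and $w_1,\dots,w_k$ be as in Theorem 1.2. For all $f_1,\dots,f_k:\Gamma\backslash X\to[-1,1]$,*
$$\left|\int_\Omega\prod_{i=1}^k f_i(\varphi(w_i))\,dm(\varphi)-\prod_{i=1}^k\int_\Omega f_i\,dm\right|\le k\,q^{-\kappa D}.$$
*If every $f_i$ has mean zero, then the factor $k$ may be omitted.*

Thus the six chambers in Example 1.1 become almost independent after projection to $\Gamma\backslash X$. For another example, suppose that $\Gamma$ acts freely on chambers with $N$ orbits, and that $D\geq D_0$ and $q^{\kappa D}>kN^k$. Then for any chambers $c_1,\dots,c_k$, some marked apartment satisfies $\varphi(w_i)\in\Gamma c_i$ for all $i$.

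Our third result extends the cocycle rigidity theorem of Katok and Spatzier [KS94] to these flows. A *Hölder cocycle* is a family $(b_\lambda)_{\lambda\in\Lambda}$ of Hölder functions on $\Omega$ with $b_{\lambda\lambda'}=b_\lambda+\lambda b_{\lambda'}$.

**Theorem 1.4.** *Suppose that $\Gamma$ is cocompact. For every Hölder cocycle there is a Hölder function $u$ such that $b_\lambda=\lambda u-u+\int b_\lambda\,dm$ for all $\lambda\in\Lambda$.*

We also obtain a central limit theorem; see Corollary 5.3.

### 1.3. Discussion of related and further work

The measure $m$ is one of the measures constructed in [BCL19, LW26]. Our description of it labels the chambers of a panel other than the gate. Such labels were used by Milićević, Schwer, and Thomas [MST22] to replace the root group parameters of [PRS09] in an arbitrary affine building. The repeated use of reflections together with the Cauchy–Schwarz inequality is familiar from reflection positivity [FILS78] and from the work of Conlon and Lee [CL17] on graph norms. The measure $m$ need not be reflection positive, and Proposition 3.2 supplies the correction. Lemma 4.2 is a group-free form of the Mautner phenomenon.

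We assume no spectral gap, since a uniform one is proved in Proposition 4.3. For the finite-index subgroups of a fixed cocompact lattice, a uniform gap also follows from Oppenheim's proof of property (T) [Opp24]. Transfer operators on the space of sectors are studied in [HKW26]. The exponent in [BEG20] depends on $k$. For one-parameter homogeneous flows and their time changes, an exponent independent of $k$ is obtained in [DQ26].

Our value of $\kappa$ is very small, and we do not know the optimal one. Irreducibility of $W$ is used in an essential way, so our methods leave open the case of irreducible lattices in products of trees.

### 1.4. Organization of the paper

Section 2 contains the background on walls and isometries, and constructs $m$. In Section 3 we prove the reflection identity and deduce two folding inequalities. Section 4 shows that a local function is almost independent of any distant half-apartment. These results are combined in Section 5, which contains the proofs of Theorems 1.2, 1.3, and 1.4.

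## 2. Walls, isometries, and lattices

This section fixes our notation, following [AB08]. We treat the Coxeter complex in Section 2.1, count extensions of isometries in Section 2.2, and define the measure in Section 2.3.

Throughout, $c$ and $C$ in estimates denote positive constants which depend only on $(W,S)$ and may change from line to line. Since $q\ge2$, a factor $Cn$ in front of $q^{-cn}$ can be absorbed by decreasing $c$, once $n$ exceeds a constant. We do this without further comment.

### 2.1. Walls and half-apartments

We realize $W$ as the affine Weyl group of a reduced irreducible root system $\Phi\subset V^*$ of rank $r$, with positive roots $\Phi^+$. For $\alpha\in\Phi$ and $j\in\mathbb Z$, the reflection in the wall $H_{\alpha,j}=\{\alpha=j\}$ is
$$s_{\alpha,j}(x)=x-(\alpha(x)-j)\alpha^\vee .$$
Let $x_w\in V$ be the barycenter of the alcove $w$, so that $0<\alpha(x_1)<1$ for $\alpha\in\Phi^+$. The *half-apartments* are the sets
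$$A_{\alpha,j}=\{w\in W:\alpha(x_w)<j\}.$$
A wall *cuts* a set $K\subseteq W$ if $K$ has alcoves on both sides of it. A set is *convex* if it is an intersection of half-apartments, or equivalently if it is closed under minimal galleries. A set and its convex hull are cut by the same walls.

The metric $d$ is left-invariant, and $d(1,w)\le\ell(w)\le|\Phi^+|\,d(1,w)$, where $\ell$ is the length function. Moreover, $d(v,w)$ differs from $\max_\alpha|\alpha(x_v-x_w)|$ by less than $1$. The ball $B_R$ is finite and convex, and it is cut by at most $2R$ walls from each parallel class. For $w\in B_R$ and $\alpha\in\Phi$ we have $|\alpha(x_w)|<R+1$.

### 2.2. Extending isometries

We regard $X$ as a set of chambers with Weyl distance $\delta:X\times X\to W$. Every panel of type $s$ has the same number $q_s+1$ of chambers, and $q_s$ depends only on the conjugacy class of $s$ [Par06, §2]. So each wall $H$ has a parameter $q_H\ge q$, which is constant on $W$-orbits of walls.

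An *isometry* of $K\subseteq W$ is a map $\psi:K\to X$ with $\delta(\psi(v),\psi(w))=v^{-1}w$. We use the following standard facts from [AB08, Chapter 5].

* **(B1)** Every isometry of a subset of $W$ extends to an isometry of $W$.
* **(B2)** Two isometries of $W$ which agree on $K$ agree on the convex hull of $K$.
* **(B3)** A gallery without repeated consecutive chambers, whose type is a reduced word for $w$, joins chambers at Weyl distance $w$.

The next result says that an extension of an isometry is specified by one label for each new wall.

**Lemma 2.1.** *Let $\emptyset\ne K\subseteq K'\subseteq W$, and suppose that the set $\mathcal H$ of walls which cut $K'$ but not $K$ is finite. Then every isometry of $K$ has exactly $\prod_{H\in\mathcal H}q_H$ extensions to $K'$.*

*Proof.* We induct on $|\mathcal H|$. By (B1) and (B2), we may assume that $K$ and $K'$ are convex. If $K\neq K'$, choose adjacent alcoves $u\in K$ and $v=us\in K'\setminus K$. By convexity, the wall $H$ between them does not cut $K$. It is the only wall which cuts $K\cup\{v\}$ but not $K$.

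Let $\psi$ be an isometry of $K$. For every $w\in K$ we have $\ell(w^{-1}us)>\ell(w^{-1}u)$, so $\psi(u)$ is the gate of its $s$-panel with respect to $\psi(w)$. Hence each of the other $q_H$ chambers of this panel is at Weyl distance $w^{-1}v$ from $\psi(w)$. Thus $\psi$ has exactly $q_H$ extensions to $K\cup\{v\}$, and we apply induction to $K\cup\{v\}\subseteq K'$. ∎

### 2.3. The space of apartments

Let $\mathcal F$ be the locally compact space of isometries $W\to X$. By Lemma 2.1, there is a unique Borel measure $\mu$ on $\mathcal F$ such that
$$\mu\{\varphi:\varphi|_K=\psi\}=\prod_{H\text{ cuts }K}q_H^{-1}$$
for every finite nonempty $K\subset W$ and every isometry $\psi$ of $K$. It is invariant under $W$ and under $\Gamma$.

That $\Gamma$ is a *lattice* means that its chamber stabilizers are finite, and that the sum of the reciprocals of their orders over $\Gamma\backslash X$ is finite. We identify functions on $\Omega=\Gamma\backslash\mathcal F$ with $\Gamma$-invariant functions on $\mathcal F$. Choose a Borel function $\chi\ge0$ on $\mathcal F$ with $\sum_{\gamma\in\Gamma}\chi(\gamma\varphi)=1$ for all $\varphi$, and put
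$$\int f\,dm=\int_{\mathcal F}f\chi\,d\mu\Big/\int_{\mathcal F}\chi\,d\mu .$$
This is independent of $\chi$, and so $m$ is $W$-invariant. For any $u\in W$, we can choose $\chi$ to depend only on $\varphi(u)$. The measure $m$ has full support. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of the real Hilbert space $L^2(\Omega,m)$.

## 3. Conditional expectations and folding

In this section we develop the tool which replaces root groups. Section 3.1 describes conditional expectations combinatorially. The reflection identity is proved in Section 3.2, and in Section 3.3 we iterate it across a family of parallel walls.

### 3.1. Local functions

A bounded function $f$ on $\Omega$ is *carried by* $L\subseteq W$ if $f(\varphi)$ depends only on $\varphi|_L$. It is *local* if it is carried by a finite set. Local functions are dense in $L^2$. If $f$ is carried by $L$, then $wf$ is carried by $wL$.

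Let $f$ be carried by the finite set $L$, and let $K\subseteq W$ be nonempty. Define $E_Kf(\varphi)$ to be the mean of $f$ over the extensions of $\varphi|_K$ to $K\cup L$. By Lemma 2.1, there are finitely many extensions, and the mean does not depend on the choice of $L$.

**Lemma 3.1.** *Let $f$ be carried by the finite set $L$, and let $K\ne\emptyset$.*

1. *Suppose that $K\subseteq K'$, and that $K'$ is not cut by any wall which cuts $K\cup L$ but not $K$. Then $E_{K'}f=E_Kf$.*
2. *The function $E_Kf$ is local, and it is the conditional expectation of $f$ given $\varphi|_K$.*

*Proof.* In (1), a wall cuts $K'\cup L$ but not $K'$ if and only if it cuts $K\cup L$ but not $K$. So the two means are taken over sets of the same size. Restriction is an injection from one set to the other, hence a bijection.

For finite $K$, part (2) follows from the definition of $\mu$, on choosing $\chi$ to depend only on $\varphi(u)$ for some $u\in K$. For infinite $K$, fix $u\in K$. Only finitely many walls cut $L\cup\{u\}$, so (1) gives $E_Kf=E_{K_0}f$ for all sufficiently large finite $K_0\subset K$. ∎

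Thus $E_K$ extends to an orthogonal projection of $L^2$ which is a contraction on $L^\infty$. We have $wE_K=E_{wK}w$, and $E_KE_{K'}=E_K$ for $K\subseteq K'$. For $K=A_{\alpha,j}$ we write $E_{\alpha,j}$.

### 3.2. The reflection identity

For functions of a single chamber adjacent to $H$, the next result reduces to the quadratic relation of the Hecke algebra.

**Proposition 3.2.** *Let $H=H_{\alpha,j}$ and $\sigma=s_{\alpha,j}$, and let $f$ be a local function carried by a finite subset of $W\setminus A_{\alpha,j}$. Then*
$$\|E_{\alpha,j}f\|^2=\left(1-\frac1{q_H}\right)\langle f,\sigma f\rangle+\frac1{q_H}\|E_{\alpha,j+1}f\|^2 .$$

*Proof.* Put $A=A_{\alpha,j}$, $A^+=A_{\alpha,j+1}$, and $B=W\setminus A=\sigma A$. If $v\in B$ has a panel in $H$, then $A^+$ is the convex hull of $A\cup\{v\}$. Fix one such $v$, and let $u=\sigma v$.

Say that two isometries $\psi,\psi'$ of $B$ *fit together* if the map equal to $\psi$ on $B$ and to $\psi'\circ\sigma$ on $A$ is an isometry of $W$. This relation is symmetric. We claim:

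$(\ast)$ If $\psi_1$ and $\psi_2$ both fit with $\psi_0$, and $\psi_1(v)\ne\psi_2(v)$, then $\psi_1$ fits with $\psi_2$.

Indeed, let $v'\in B$ have a panel in $H$. The chambers $\psi_1(v')$ and $\psi_2(v')$ both lie in the corresponding panel of $\psi_0(v')$. They are distinct, since otherwise (B2) would give $\psi_1(v)=\psi_2(v)$. Now a minimal gallery from $b\in B$ to $a\in A$ crosses $H$ exactly once, at some such $v'$. Map its first part by $\psi_1$ and its second part by $\psi_2\circ\sigma$. The result is a gallery of the same reduced type without repetitions. By (B3) we get $\delta(\psi_1(b),\psi_2(\sigma a))=b^{-1}a$, which proves $(\ast)$.

Fix $\varphi\in\mathcal F$, and let $\pi$ be the panel containing $\varphi(u)$ and $\varphi(v)$. The isometries $\varphi|_B$ and $(\varphi\cdot\sigma)|_B$ fit together, and they send $v$ to $\varphi(v)$ and $\varphi(u)$, respectively. For $z\in\pi\setminus\{\varphi(u)\}$, let $N_\varphi(z)$ be the set of isometries of $B$ which send $v$ to $z$ and fit with $(\varphi\cdot\sigma)|_B$. By $(\ast)$,
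$$N_\varphi(z)=N_{\varphi\cdot\sigma}(z)\qquad\text{for all } z\in\pi\setminus\{\varphi(u),\varphi(v)\}.$$

Let $L\subset B$ be a finite set carrying $f$, and let $g_\varphi(z)$ be the mean of $f$ over the finite set $\{\psi|_L:\psi\in N_\varphi(z)\}$. Then $E_{A^+}f(\varphi)=g_\varphi(\varphi(v))$, while $E_Af(\varphi)$ is the mean of the $q_H$ numbers $g_\varphi(z)$. Hence $G=q_HE_Af-E_{A^+}f$ satisfies
$$G(\varphi)=\sum_{z\in\pi\setminus\{\varphi(u),\varphi(v)\}}g_\varphi(z)=G(\varphi\cdot\sigma).$$
It follows that $\langle G,f\rangle=\langle G,\sigma f\rangle$. The left side equals $q_H\|E_Af\|^2-\|E_{A^+}f\|^2$. Since $\sigma f$ is carried by $A$, the right side equals $(q_H-1)\langle f,\sigma f\rangle$. ∎

### 3.3. Folding inequalities

We first iterate Proposition 3.2 for a single function.

**Corollary 3.3.** *Let $n\ge1$, and let $f$ be carried by a finite subset of $W\setminus A_{\alpha,j+n-1}$. Then*
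$$\|E_{\alpha,j}f\|^2\le\max_{j\le i<j+n}|\langle f,s_{\alpha,i}f\rangle|+q^{-n}\|f\|^2 .$$

*Proof.* Applying the proposition $n$ times expresses $\|E_{\alpha,j}f\|^2$ as a convex combination of the numbers $\langle f,s_{\alpha,i}f\rangle$ and $\|E_{\alpha,j+n}f\|^2$. The last of these has weight at most $q^{-n}$. ∎

For a product of functions, we may discard the factors on one side of a wall and replace them by mirror images of the others. We can prescribe the family of walls, but not which of its members is used.

**Corollary 3.4.** *Let $g_1,\dots,g_k$ be carried by finite nonempty sets $L_1,\dots,L_k$, with $|g_i|\le1$. Let $\alpha\in\Phi$, and let $J\subset\mathbb Z$ be a finite nonempty set such that no wall $H_{\alpha,j}$ with $j\in J$ cuts any $L_i$. Let $F_j$ be the product of those $g_i$ for which $L_i\cap A_{\alpha,j}=\emptyset$. Then*
$$\left|\int g_1\cdots g_k\,dm\right|^2\le\max_{j\in J}\left|\int F_j\cdot s_{\alpha,j}F_j\,dm\right|+q^{-|J|}.$$

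*Proof.* Let $M$ be the maximum on the right, and put $e_j=\|E_{\alpha,j}F_j\|^2$. The factors omitted from $F_j$ are carried by $A_{\alpha,j}$, so the left side is at most $e_j$ for every $j\in J$.

Let $j<j'$ be consecutive elements of $J$. Then $F_j=GF_{j'}$, where $|G|\le1$ and $G$ is carried by $A_{\alpha,j'}$. Hence
$$\|E_{\alpha,j+1}F_j\|^2\le\|E_{\alpha,j'}F_j\|^2\le e_{j'} .$$
Proposition 3.2 now gives $e_j-M\le(e_{j'}-M)/q_H$, where $H=H_{\alpha,j}$. For the largest $j\in J$, the same inequality holds with $1$ in place of $e_{j'}$. Therefore $e_{\min J}-M\le q^{-|J|}$. ∎

## 4. Decay of correlations with a half-apartment

The goal of this section is Proposition 4.4, which gives exponential decay of correlations in every direction, including the singular ones. Section 4.1 shows that vanishing in one root direction forces decay in all of them. We apply this to functions of one chamber in Section 4.2, and to all local functions in Section 4.3.

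### 4.1. Passing between root directions

**Lemma 4.1.** *The graph on $\Phi$ in which distinct roots $\alpha$ and $\beta$ are adjacent when $\beta(\alpha^\vee)>0$ is connected.*

*Proof.* Two roots which are neither proportional nor orthogonal lie in a subsystem of type $A_2$, $B_2$, or $G_2$. Consecutive roots of such a subsystem form acute angles, so the subsystem lies in one component. The Dynkin diagram is connected and $r\ge2$, so all simple roots and their negatives lie in one component. Finally, every root is non-orthogonal to some simple root. ∎

**Lemma 4.2.** *Let $f$ be carried by $B_R$, and suppose that $E_Af=0$ for a half-apartment $A$ whose wall cuts $B_R$. Then*
$$\|E_{\alpha,-n}f\|\le q^{-cn}\|f\|\qquad\text{for all }\alpha\in\Phi\text{ and } n\ge C(R+1).$$

*Proof.* We may assume that $\|f\|=1$. Put $N_\alpha(t)=\|E_{\alpha,-t}f\|$ for integers $t$. This is non-increasing in $t$. We have $A=A_{\gamma,j}$ with $|j|\le R$, so $N_\gamma(t)=0$ for $t\ge R+1$.

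Let $\alpha$ and $\beta$ be adjacent, so that $\beta(\alpha^\vee)\ge1$, and let $t\ge R+1$. For $-4t\le i<-3t$ and $w\in B_R$ we have $\alpha(x_w)>i$, and hence
$$\beta(s_{\alpha,i}x_w)\le\beta(x_w)-(\alpha(x_w)-i)<2(R+1)+i<-t .$$
So $s_{\alpha,i}f$ is carried by $A_{\beta,-t}$, which gives $|\langle f,s_{\alpha,i}f\rangle|\le N_\beta(t)$. By Corollary 3.3,
$$N_\alpha(4t)^2\le N_\beta(t)+q^{-t}.$$

By induction on $p$, if $\alpha$ is at distance $p$ from $\gamma$ in the graph of Lemma 4.1, then $N_\alpha(4^pt)\le2q^{-t/2^p}$ for all $t\ge R+1$. Since $p<|\Phi|$, the result follows. ∎

### 4.2. Functions of one chamber

Let $\ell^2(\Gamma\backslash X)$ denote the image of $E_{\{1\}}$ in $L^2$. For $f$ in this space put $P_wf=E_{\{1\}}(wf)$. Thus $P_w$ averages over the chambers at Weyl distance $w$. These operators are contractions which preserve the mean, and $P_s$ is self-adjoint for $s\in S$. They satisfy the usual Hecke relations [Par06]:
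$$P_sP_w=P_{sw}\ \text{ if }\ \ell(sw)>\ell(w),\qquad 1-P_s^2=(1-q_s^{-1})(1-P_s).$$

**Proposition 4.3.** *If $f\in\ell^2(\Gamma\backslash X)$ has mean zero and $\ell(w)\ge C$, then $\|P_wf\|\le q^{-c\ell(w)}\|f\|$.*

*Proof.* Let $s\in S$, and let $A$ be the half-apartment which contains $s$ but not $1$. For bounded $g\in\ell^2(\Gamma\backslash X)$, Lemma 3.1(1) gives $E_Ag=E_{\{s\}}g=s(P_sg)$. So $\Delta=g-s(P_sg)$ is carried by $B_1$, and it satisfies $E_A\Delta=0$ and $\|\Delta\|\le\|g\|$.

Any $w\in W$ with $w\neq 1$ lies in $A_{\alpha,-n}$ for some root $\alpha$, where $n=d(1,w)-1$. By Lemma 4.2, for every $h\in\ell^2(\Gamma\backslash X)$ and $\ell(w)\ge C$,
$$|\langle\Delta,wh\rangle|\le q^{-c\ell(w)}\|g\|\,\|h\| .$$
If $\ell(sw)>\ell(w)$, then
$$\langle\Delta,wh\rangle=\langle g,P_wh\rangle-\langle P_sg,P_{sw}h\rangle=\langle g,(1-P_s^2)P_wh\rangle=(1-q_s^{-1})\langle g,(P_w-P_{sw})h\rangle .$$
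We conclude that, in operator norm,
$$\|P_w-P_{sw}\|\le q^{-c\ell(w)}\qquad\text{whenever }\ell(sw)>\ell(w)\ge C.\tag{4.1}$$

Since $W$ is infinite, there is a sequence $w=v_0,v_1,v_2,\dots$ with $v_{i+1}\in Sv_i$ and $\ell(v_{i+1})=\ell(v_i)+1$. By (4.1), the operators $P_{v_i}$ converge to an operator $Q$ with $\|P_w-Q\|\le q^{-c\ell(w)}$.

For each $s\in S$, the operator $(P_s-1)P_{v_i}$ equals $P_{sv_i}-P_{v_i}$ if $\ell(sv_i)>\ell(v_i)$, and equals $P_s(P_{v_i}-P_{sv_i})$ otherwise. In both cases it tends to zero by (4.1). Hence $P_sQf=Qf$ for all $s$. So $Qf$ is constant on every panel, and therefore constant on $X$. Its mean is zero, so $Qf=0$. ∎

### 4.3. Local functions

**Proposition 4.4.** *Let $f$ be carried by $B_R$ and have mean zero. Then*
$$\|E_{\alpha,-n}f\|\le q^{-cn}\|f\|\qquad\text{for all }\alpha\in\Phi\text{ and } n\ge C(R+1).$$

*Proof.* List the alcoves of $B_R$ as $u_0=1,u_1,u_2,\dots$ so that each $u_i$ with $i\ge 1$ is adjacent to an earlier one, say across the wall $H_i$. Put $K_i=\{u_0,\dots,u_i\}$, and write
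$$f=f_0+\sum_{i\ge1}\Delta_i,\qquad f_0=E_{K_0}f,\qquad\Delta_i=E_{K_i}f-E_{K_{i-1}}f .$$
Each summand has norm at most $\|f\|$.

The only wall which can cut $K_i$ but not $K_{i-1}$ is $H_i$. If $H_i$ cuts $K_{i-1}$, then $\Delta_i=0$ by Lemma 2.1. The other case occurs once for each wall cutting $B_R$, so at most $R|\Phi|$ times. In that case, let $A$ be the half-apartment bounded by $H_i$ which contains $K_{i-1}$. Lemma 3.1(1) gives $E_A\Delta_i=E_{K_{i-1}}\Delta_i=0$, so Lemma 4.2 applies to $\Delta_i$. The terms $\Delta_i$ therefore contribute at most $R|\Phi|q^{-cn}\|f\|$ to $\|E_{\alpha,-n}f\|$.

To treat $f_0$, apply Corollary 3.3 with the $\lfloor n/2\rfloor$ consecutive walls starting at $H_{\alpha,-n}$. Each reflection $\sigma$ which occurs has $\ell(\sigma)\ge n/2$, and $\langle f_0,\sigma f_0\rangle=\langle f_0,P_\sigma f_0\rangle$. Since $f_0$ has mean zero, Proposition 4.3 gives $\|E_{\alpha,-n}f_0\|\le q^{-cn}\|f\|$. ∎

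## 5. Multiple mixing and rigidity

We now prove the results of the introduction. In Section 5.1 we show that $r$ successive folds isolate one factor of an arbitrary correlation. Theorems 1.2 and 1.3 are deduced in Section 5.2, and Theorem 1.4 in Section 5.3.

### 5.1. Isolating one factor

The Dynkin diagram of $\Phi$ is a tree. By removing leaves one at a time, we number the simple roots $\alpha_1,\dots,\alpha_r$ so that each $\alpha_p$ with $p<r$ is joined to a later one. Choose $\beta_p=\pm\alpha_p$ so that joined nodes receive opposite signs. Then $\beta_{p'}(\beta_p^\vee)\ge0$ for all $p$ and $p'$. Put
$$\xi_p=\beta_p+\dots+\beta_r,\qquad \xi_{r+1}=0,\qquad\nu_p=\xi_{p+1}(\beta_p^\vee),\qquad\xi=\xi_1 .$$
By our choices, $\nu_p\ge1$ for $p<r$.

**Proposition 5.1.** *For $1\le i\le k$, let $w_i\in W$, and let $f_i$ be carried by $B_{R_i}$ with $|f_i|\le1$. Suppose that $f_1$ has mean zero, and that for all $i>1$,*
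$$\xi(x_{w_i})\le\xi(x_{w_1})\qquad\text{and}\qquad d(w_1,w_i)\ge D .$$
*If $D\ge C(1+\sum_iR_i)$, then $\left|\int\prod_iw_if_i\,dm\right|\le q^{-cD}$.*

*Proof.* Put $x=x_{w_1}$ and $n=\lfloor D/(8\cdot3^r|\Phi|)\rfloor$. By taking $C$ large, we ensure that $n\ge2^{r+1}\sum_iR_i$, and that $n$ is large enough for Proposition 4.4 to apply to $f_1$. A *configuration* is a finite list of functions of the form $wf_i$. We say that such a factor has *center* $x_w$ and *carrier* $wB_{R_i}$.

*Step 1: folding.* We construct configurations $\mathcal C_1,\dots,\mathcal C_{r+1}$, starting from $\mathcal C_1=(w_if_i)_i$. Each $f_i$ will occur at most $2^{p-1}$ times in $\mathcal C_p$. Let $I_p$ be the integral of the product of the factors of $\mathcal C_p$.

Given $\mathcal C_p$, consider the $3^{r-p}n$ walls $H_{\beta_p,j}$ with
$$3^{r-p}n<\beta_p(x)-j<2\cdot3^{r-p}n .$$
At most $2^p\sum_iR_i\le n/2$ of them cut the carrier of a factor of $\mathcal C_p$. Apply Corollary 3.4 to the others, and let $j_p$ be an index attaining the maximum there. Call a factor *retained* if its center $z$ satisfies $\beta_p(z)>j_p$. Let $\mathcal C_{p+1}$ consist of the retained factors together with their images under $s_{\beta_p,j_p}$. Then
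$$|I_p|^2\le|I_{p+1}|+q^{-n/2}.\tag{5.1}$$
The numbers $\tau_p=\beta_p(x)-j_p$ satisfy
$$\tau_p>n,\qquad\tau_p>\sum_{p'>p}\tau_{p'},\qquad\sum_p\tau_p<3^rn.\tag{5.2}$$
Since $\tau_p>0$, the original factor $w_1f_1$ is retained at every stage.

*Step 2: no other factor of $\mathcal C_r$ is retained.* Consider a retained factor of $\mathcal C_r$. It descends from some factor $w_if_i$ of $\mathcal C_1$. Let $x+y_p$ be the center of its ancestor in $\mathcal C_p$. Put $\epsilon_p=1$ if the mirror image was taken at stage $p<r$, and $\epsilon_p=0$ otherwise, with $\epsilon_r=0$. Every ancestor was retained, so
$$t_p:=\beta_p(y_p)+\tau_p>0,\qquad y_{p+1}=y_p-\epsilon_pt_p\beta_p^\vee ,$$
where the second equation defines $y_{r+1}$. It follows that
$$\xi_{p+1}(y_{p+1})=\xi_p(y_p)+\tau_p-t_p(1+\epsilon_p\nu_p).$$
Summing over $p$ gives
$$\sum_{p=1}^rt_p(1+\epsilon_p\nu_p)=\xi(y_1)+\sum_{p=1}^r\tau_p.\tag{5.3}$$

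By hypothesis $\xi(y_1)\le0$, so $\sum_pt_p<3^rn$. Cartan integers have absolute value at most $3$, and hence for each $p$,
$$|\beta_p(y_1)|\le|t_p-\tau_p|+3\sum_{p'<p}t_{p'}\le4\cdot3^rn .$$
Every root is a sum of at most $|\Phi|$ of the roots $\pm\beta_p$. Therefore $d(w_1,w_i)<1+4\cdot3^r|\Phi|n\le D$. This forces $i=1$ and $y_1=0$.

Suppose now that some $\epsilon_p$ equals $1$, and take the least such $p$. Then $y_1=\dots=y_p=0$, so $t_{p'}=\tau_{p'}$ for $p'\le p$. Now (5.3) gives $\tau_p\nu_p\le\sum_{p'>p}\tau_{p'}$. As $\nu_p\ge1$, this contradicts (5.2). So our factor is the original $w_1f_1$.

*Step 3: conclusion.* By Step 2, $I_{r+1}=\langle w_1f_1,\,s_{\beta_r,j_r}w_1f_1\rangle$. The second function is carried by $A_{\beta_r,j_r}$. Since $\tau_r>n$, the half-apartment $w_1^{-1}A_{\beta_r,j_r}$ is contained in $A_{\alpha,-n}$ for some root $\alpha$. Proposition 4.4 gives $|I_{r+1}|\le q^{-cn}$, and we may take $c\le1/2$. Applying (5.1) for $p=r,\dots,1$, we obtain $|I_1|\le2q^{-cn/2^r}$, as required. ∎

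### 5.2. Mixing of all orders

We next remove the hypotheses on $f_1$.

**Corollary 5.2.** *Let $f_i$ be carried by $B_{R_i}$ with $|f_i|\le1$. If $D=\min_{i\ne j}d(w_i,w_j)\ge C(1+\sum_iR_i)$, then*
$$\left|\int\prod_iw_if_i\,dm-\prod_i\int f_i\,dm\right|\le kq^{-cD}.$$

*Proof.* Renumber so that $\xi(x_{w_1})\ge\dots\ge\xi(x_{w_k})$, and put $m_i=\int f_i\,dm$. The difference to be estimated equals
$$\sum_{j=1}^{k}m_1\cdots m_{j-1}\int w_j(f_j-m_j)\prod_{i>j}w_if_i\,dm .$$
Apply Proposition 5.1 to each term, with $(f_j-m_j)/2$ as the first function. ∎

*Proof of Theorem 1.3.* Take all $R_i=0$ in Corollary 5.2. For the last assertion, renumber as in that proof and apply Proposition 5.1 directly. ∎

*Proof of Theorem 1.2.* Put $f_i^{(0)}=E_{B_0}f_i$, and $f_i^{(R)}=E_{B_R}f_i-E_{B_{R-1}}f_i$ for $R\ge1$. Then $f_i=\sum_Rf_i^{(R)}$ uniformly, $f_i^{(R)}$ is carried by $B_R$, and $|f_i^{(R)}|\le q^{-\theta R}$.

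Expand the difference in the theorem as a sum over tuples $(R_1,\dots,R_k)$, and write $\rho=\sum_iR_i$. Let $c$ and $C$ be the constants of Corollary 5.2, and assume $D\ge2C$. If $D\ge C(1+\rho)$, the corresponding term is at most $kq^{-cD}q^{-\theta\rho}$ in absolute value. Otherwise $\rho>D/(2C)$, and the term is at most
$$2q^{-\theta\rho}\le2q^{-\theta D/(4C)}q^{-\theta\rho/2}.$$
The sum of $q^{-\theta\rho/2}$ over all tuples is at most $(1-2^{-\theta/2})^{-k}$, and $k+2\le3^k$. The estimate follows for any $\kappa\le\min(c,1/(4C))$. Mixing of all orders for bounded measurable functions follows by approximating them in $L^1$ with uniformly bounded local functions. ∎

**Corollary 5.3.** *Let $(F_n)$ be a Følner sequence in an infinite subgroup $\Lambda'\le\Lambda$, and let $f$ be Hölder with mean zero. Then $|F_n|^{-1/2}\sum_{\lambda\in F_n}\lambda f$ converges in distribution to the centered Gaussian of variance $\sum_{\lambda\in\Lambda'}\langle\lambda f,f\rangle$.*

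*Proof.* Björklund and Gorodnik [BG20, Theorem 1.1] prove this conclusion for any action of a group of subexponential growth which is exponentially mixing of all orders on an invariant algebra of bounded functions. It suffices that the norm on this algebra dominate the supremum norm, be submultiplicative up to a constant, and grow at most exponentially under the action. Here $\|fg\|_\theta\le2\|f\|_\theta\|g\|_\theta$ and $\|wf\|_\theta\le2q^{\theta d(1,w)}\|f\|_\theta$, so Theorem 1.2 supplies the remaining hypothesis. ∎

### 5.3. Cocycle rigidity

The first step below is the higher rank argument of [KS94]. The second is a Livšic-type regularity argument, which we carry out using Lemma 3.1.

*Proof of Theorem 1.4.* The map $\lambda\mapsto\int b_\lambda\,dm$ is a homomorphism, so we may assume that all $b_\lambda$ have mean zero. Fix $a\in\Lambda$ whose translation vector satisfies $\alpha(a)\ge1$ for all $\alpha\in\Phi^+$. Put $f=b_a$, and choose $\theta$ with $\|f\|_\theta<\infty$. By Theorem 1.2, $\langle\lambda g,f\rangle$ decays exponentially in $d(1,\lambda)$ for every Hölder $g$.

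*Step 1: a solution in $L^2$.* For every $\lambda\in\Lambda$, the cocycle identity gives
$$\lambda f-f=ab_\lambda-b_\lambda.\tag{5.4}$$
By telescoping, the sum $\sum_{n\in\mathbb Z}\langle a^n\lambda f,f\rangle$ is therefore independent of $\lambda$. Since $r\ge2$, we may let $\lambda$ move away from the line through $a$, and then the sum tends to zero. Hence $\sum_n\langle a^nf,f\rangle=0$.

It follows that $S_N=\sum_{0\le n<N}a^nf$ satisfies
$$\|S_N\|^2=-\sum_{n\in\mathbb Z}\min(|n|,N)\langle a^nf,f\rangle,$$
which is bounded in $N$. Let $u$ be a weak limit point of $-S_N$. We have $aS_N-S_N=a^Nf-f$, and $a^Nf\to0$ weakly, so $f=au-u$.

*Step 2: regularity.* For $R\ge1$, put
$$K^+=\{w:\lfloor\alpha(x_w)\rfloor\ge-R\alpha(a)\ \text{ for all }\alpha\in\Phi^+\},$$
$$K^-=\{w:\lfloor\alpha(x_w)\rfloor\le R\alpha(a)\ \text{ for all }\alpha\in\Phi^+\}.$$
Then $a^{\pm i}B_{R+i}\subseteq K^\pm$ for $i\ge0$. Hence
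$$\|(1-E_{K^+})a^if\|_\infty\le2q^{-\theta(R+i)}\|f\|_\theta,\qquad(1-E_{K^+})a^nu\to0\ \text{ in } L^2\text{ as } n\to\infty.$$
Since $u=a^nu-\sum_{0\le i<n}a^if$, we obtain $\|u-E_{K^+}u\|_\infty\le Mq^{-\theta R}$, with $M$ independent of $R$. The identity $u=a^{-n}u+\sum_{1\le i\le n}a^{-i}f$ gives the same bound for $K^-$.

The set $K_R=K^+\cap K^-$ contains the alcoves $a^{R}$ and $a^{-R}$. So a wall which cuts $K^-$ but not $K_R$ has the form $H_{\alpha,j}$ with $\alpha\in\Phi^+$ and $j\le-R\alpha(a)$. Such a wall does not cut $K^+$. By Lemma 3.1(1), we get $E_{K^+}E_{K^-}=E_{K_R}$. Therefore
$$\|u-E_{K_R}u\|_\infty\le\|u-E_{K^+}u\|_\infty+\|E_{K^+}(u-E_{K^-}u)\|_\infty\le2Mq^{-\theta R}.$$
We have $K_R\subseteq B_{hR}$, where $h=\max_\alpha\alpha(a)$. As $\Gamma$ is cocompact, $E_{K_R}u$ is a bounded function carried by $B_{hR}$. So $u$ agrees almost everywhere with a Hölder function of exponent $\theta/h$, which we again call $u$.

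*Step 3: the other translations.* By (5.4) and Step 1, the function $b_\lambda-(\lambda u-u)$ is $a$-invariant. It has mean zero and $a$ is mixing, so it vanishes almost everywhere. It is continuous and $m$ has full support, so it vanishes identically. ∎

## Bibliography

[AB08] P. Abramenko and K. S. Brown, *Buildings: Theory and Applications*, Graduate Texts in Mathematics 248, Springer, 2008.

[BCL19] U. Bader, P.-E. Caprace, and J. Lécureux, On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow, *J. Amer. Math. Soc.* 32 (2019).

[BEG20] M. Björklund, M. Einsiedler, and A. Gorodnik, Quantitative multiple mixing, *J. Eur. Math. Soc.* 22 (2020).

[BG20] M. Björklund and A. Gorodnik, Central limit theorems for group actions which are exponentially mixing of all orders, *J. Anal. Math.* 141 (2020).

[CL17] D. Conlon and J. Lee, Finite reflection groups and graph norms, *Adv. Math.* 315 (2017).

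[DQ26] C. Dong and Q. Qiao, Exponential mixing for smooth time changes of partially hyperbolic homogeneous flows, arXiv:2612.40993.

[FILS78] J. Fröhlich, R. Israel, E. H. Lieb, and B. Simon, Phase transitions and reflection positivity I, *Comm. Math. Phys.* 62 (1978).

[HKW26] J. Hilgert, D. Kahl, and T. Weich, Spectral theory for transfer operators on compact quotients of Euclidean buildings, arXiv:2603.26949.

[KS94] A. Katok and R. J. Spatzier, First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity, *Publ. Math. IHÉS* 79 (1994).

[Led78] F. Ledrappier, Un champ markovien peut être d'entropie nulle et mélangeant, *C. R. Acad. Sci. Paris Sér. A* 287 (1978).

[LW26] J. Lécureux and S. Witzel, The normal subgroup theorem for lattices on two-dimensional Euclidean buildings, arXiv:2605.06163.

[Moz92] S. Mozes, Mixing of all orders of Lie groups actions, *Invent. Math.* 107 (1992).

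[Moz95] S. Mozes, Actions of Cartan subgroups, *Israel J. Math.* 90 (1995).

[MST22] E. Milićević, P. Schwer, and A. Thomas, Chimney retractions in affine buildings encode orbits in affine flag varieties, arXiv:2207.12923.

[Opp24] I. Oppenheim, Property (T) for groups acting on affine buildings, arXiv:2410.05716.

[Par06] J. Parkinson, Buildings and Hecke algebras, *J. Algebra* 297 (2006).

[PRS09] J. Parkinson, A. Ram, and C. Schwer, Combinatorics in affine flag varieties, *J. Algebra* 321 (2009).
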